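\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3.2cm,vmargin=3.3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Ql}{\overline{\mathbf Q}_\ell}
\newcommand{\V}{\mathbb V}
\newcommand{\LL}{\mathsf L}
\newcommand{\one}{\mathbf 1}
\newcommand{\Mb}{\overline M}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\IC}{IC}

\title{Motivic local systems on the thrice-punctured line over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

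\begin{document}

\begin{abstract}
The only hyperbolic curve over $\Q$ with good reduction at every prime is $M_{0,4}=\PP^1\setminus\{0,1,\infty\}$. Its integral model has no nontrivial finite \'etale covers, and the standard constructions of nonconstant pure local systems on it all have bad reduction somewhere. We construct a pure compatible system of geometric origin on $M_{0,4}$ which has infinite monodromy and good reduction at every prime. As an application, we show that every abelian number field lies in the field generated by a Frobenius trace of a geometric Galois representation of conductor one.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Good reduction of local systems}
We regard $M_{0,4}=\PP^1\setminus\{0,1,\infty\}$ as a scheme over $\Z$, with coordinate $\lambda$. A \emph{compatible system} on $M_{0,4}$ is a family of lisse $\Ql$-sheaves $\mathcal H_\ell$ on $M_{0,4,\Q}$, one for each prime $\ell$, with the following property: any two of them extend to a dense open subscheme of $M_{0,4}$, on which their characteristic polynomials of Frobenius are rational and equal. The system has \emph{good reduction everywhere} if each $\mathcal H_\ell$ extends to a lisse sheaf on $M_{0,4}[1/\ell]$.

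It is convenient to allow formal differences. A \emph{virtual system} on $M_{0,n}$ is a family of classes $\mathcal G_\ell$ in the Grothendieck groups of lisse sheaves on $M_{0,n}[1/\ell]$, such that for odd $q$ the trace of Frobenius at each point of $M_{0,n}(\F_q)$ is an integer independent of $\ell\nmid q$. Thus good reduction everywhere is part of this definition.

We write $\LL=[\Ql(-1)]$. We write $S[k]$ for the Galois representation attached to the cusp forms of weight $k$ for $\mathrm{SL}_2(\Z)$, and $\tau_k(q)$ for the trace on it of the geometric Frobenius of $\F_q$.

\subsection{Results}
By the theorems of Minkowski and of Abrashkin and Fontaine \cite{Abr,Fon}, $M_{0,4}$ is the only hyperbolic curve over $\Z$. Its \'etale fundamental group is trivial, by Abhyankar's lemma and Minkowski's theorem; see \cite{Iha,SY} for related results. The polylogarithm sheaves have good reduction everywhere, but their pure pieces are constant. The Legendre family $E_\lambda\colon y^2=x(x-1)(x-\lambda)$ has bad reduction at $2$. More generally, Katz's construction of rigid local systems of rank at least two \cite{Kat} requires inverting an integer $N\geq 2$.

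This raises the question of whether a pure motive can vary over $M_{0,4}$ without acquiring a bad prime. We know of no earlier example. Our main result is that it can.

\begin{thm}\label{thm:main}
There is a pure compatible system of geometric origin on $M_{0,4}$ which has good reduction everywhere, and whose geometric monodromy group is infinite for every $\ell$.
\end{thm}

Geometric origin is meant in the sense of \cite[6.2.4]{BBD}. Behind Theorem \ref{thm:main} is an explicit character sum. Let $q$ be odd and let $\epsilon$ be the quadratic character of $\F_q$. For a squarefree binary quartic $f$ over $\F_q$, let $s_k(f)$ be the trace of Frobenius on $\Sym^kH^1$ of the curve $y^2=f$. Let $a_q(\lambda)$ be the trace of Frobenius on $H^1(E_\lambda)$. For $\lambda\in M_{0,4}(\F_q)$, put
\[
t_q(\lambda)=\sum_{[f]}\epsilon\big(f(0)f(1)f(\lambda)f(\infty)\big)\,s_{10}(f)\;-\;\big(1+\tau_{12}(q)\big)\,a_q(\lambda)^2 ,
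\]
where the sum runs over squarefree quartics up to scalars, and $f(\infty)$ is the coefficient of $x^4$.

\begin{thm}\label{thm:trace}
There is a virtual system $\mathcal F$ on $M_{0,4}$ with trace function $t_q$. Over $\Q$, the class $\mathcal F_\ell$ is represented by a direct summand of a finite sum of shifts of $Rb_!\Ql$, where $b$ is a morphism of $\Q$-varieties independent of $\ell$.
\end{thm}

Each of the two terms of $t_q$ is wildly ramified at $2$. The content of the theorem is that the ramification cancels exactly.

From this one example we obtain many others, and also Galois representations of conductor one. Such representations are scarce in small weight \cite{CL,CT,CPT}, and those attached to Siegel modular forms of level one have totally real traces.

\begin{thm}\label{thm:applications}
\leavevmode
\begin{enumerate}
\item Let $q$ be odd. Every Galois-invariant function $M_{0,4}(\F_q)\to\Z$ has a nonzero multiple which is the trace function over $\F_q$ of a virtual system on $M_{0,4}$.
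\item Let $p$ be an odd prime and $r\geq1$. There is a variety $Y$ over $\Q$ with the following property. For every $\ell\neq p$, some direct sum $\rho$ of irreducible subquotients of $H^\bullet_c(Y_{\overline\Q},\Ql)$ is unramified outside $\ell$, and the trace of Frobenius at $p$ on $\rho$ generates a number field containing the $r$th roots of unity.
\end{enumerate}
\end{thm}

Since $Y$ does not depend on $\ell$, the representation $\rho$ is also crystalline at $\ell$ for all but finitely many $\ell$.

\subsection{Methods}
Consider the double covers of $\PP^1$ of arithmetic genus one, with a point marked above each of $0,1,\lambda,\infty$. They are parametrized by a weighted projective space $X$ over $M_{0,4}$. The first term of $t_q$ comes from the tenth symmetric power of the standard local system on the locus of smooth curves in $X$. Deformation theory shows that this sheaf has no vanishing cycles, except at a single point in characteristic $2$: the reduction of the Legendre curve.

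At that point we compare two numbers. By a theorem of Gabber, the vanishing cycles lie in a single degree, so their dimension is a difference of Euler characteristics. As in the work of Deligne and Illusie \cite{Ill81}, an Euler characteristic depends only on a Brauer character. This reduces us to the second symmetric power, where a point count suffices, and the dimension comes out as $9$. On the other hand, the perverse constituents supported on the cuspidal curves already use up $9$ dimensions. The remaining constituents are therefore unramified.

To see that the result is not constant, we sum $t_q$ over $\lambda$ using the Eichler--Shimura isomorphism, as Birch \cite{Bir} did for the moments of traces of elliptic curves. Theorem \ref{thm:applications} is deduced by tensor constructions on $M_{0,n}$. The argument is modeled on Lov\'asz's recovery of a finite structure from homomorphism counts \cite{Lov}.

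\subsection{Beyond Theorems \ref{thm:main} and \ref{thm:trace}}
For the $k$th symmetric power, with $k\geq 2$ even, the two numbers above become $3\lfloor (k+2)/4\rfloor$ and $3(1+\dim S[k+2])$. Their difference is three times the number of newforms of weight $k+2$ and level $2$, which is zero only for $k=2,4,10$. So the choice of exponent matters.

We do not determine the monodromy group in Theorem \ref{thm:main}. Nor do we construct a smooth proper scheme over the integral model of $M_{0,4}$ with the system in its cohomology.

\section{The trace function}
In this section we show that $t_q$ is not always constant, and we deduce Theorem \ref{thm:applications} from Theorem \ref{thm:trace}. Throughout, $q$ is odd and $\tau_k=\tau_k(q)$.

\subsection{The first moment}
For a subset $I\subset\PP^1(\F_q)$ of even size, let
\[
T(I)=\sum_{[f]}s_{10}(f)\prod_{x\in I}\epsilon(f(x)).
\]
Thus $t_q(\lambda)=T(\{0,1,\lambda,\infty\})-(1+\tau_{12})a_q(\lambda)^2$.

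\begin{prop}\label{prop:moment}
We have $T(\emptyset)=-(q^3-q)(1+\tau_{12})$, and $T(I)=-(q-1)(1+q+q^2+q\tau_{12})$ if $|I|=2$. Moreover,
\begin{equation}\label{eq:moment}
\sum_{\lambda\in M_{0,4}(\F_q)}t_q(\lambda)=-\tau_{16}+(2q^2-8q-3)\tau_{12}-(q^4-2q^3+6q^2+6q+12).
\end{equation}
\end{prop}

\begin{proof}
Write $\sum_E$ for the sum over elliptic curves over $\F_q$, weighted by $1/\#\mathrm{Aut}(E)$. Let $\nu(E)$ be the number of rational points of order two. The Eichler--Shimura isomorphism \cite{Del69} for $\mathrm{SL}_2(\Z)$, $\Gamma_0(2)$ and $\Gamma(2)$ gives
\[
\sum_E s_k=-1-\tau_{k+2}\quad(k\geq2\text{ even}),\qquad \sum_E\nu s_{10}=-2-2\tau_{12},\qquad\sum_\lambda a_q(\lambda)^2=q^2-2q-3 .
\]
Here we use that the cusp forms of weight $12$ for $\Gamma_0(2)$ are spanned by $\Delta(z)$ and $\Delta(2z)$, and that $\Gamma(2)$ has no cusp forms of weight $4$. Also $\tau_8=\tau_{10}=\tau_{14}=0$.

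After a choice of origin, a genus one double cover of $\PP^1$ is given by an elliptic curve $E$ and a point $P\in E(\F_q)$, the fibers being the pairs with sum $P$. Hence, on functions invariant under scaling and $\mathrm{PGL}_2(\F_q)$, the operation $(q^3-q)^{-1}\sum_{[f]}$ amounts to averaging over $P$ and applying $\sum_E$.

The number of rational roots of $f$ is the number of rational solutions of $2P'=P$. Its mean is $1$ and its mean square is $1+\nu$. So the number $m$ of points of $\PP^1(\F_q)$ where $f\neq0$ has mean $q$ and mean square $q^2+\nu$.

Put $a=s_1(f)=-\sum_x\epsilon(f(x))$. By Newton's identities, the sums of $\prod\epsilon(f(x_i))$ over ordered pairs and ordered quadruples of distinct points are
\[
a^2-m\qquad\text{and}\qquad a^4-6a^2m+3m^2+8a^2-6m .
\]
Since $a^2=s_2+q$ and $a^4=s_4+3qs_2+2q^2$, their means are
\[
s_2\qquad\text{and}\qquad s_4+(8-3q)s_2+2q-q^2+3\nu .
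\]
Now multiply by $s_{10}$, expand using $s_{10}s_k=\sum_{i=0}^kq^is_{10+k-2i}$, and apply $\sum_E$. The group $\mathrm{PGL}_2(\F_q)$ is transitive on pairs, and it acts freely on quadruples with quotient $M_{0,4}(\F_q)$. This gives the three formulas.
\end{proof}

\begin{rem}
Formula \eqref{eq:moment} provides an independent check on Theorem \ref{thm:trace}. The set $M_{0,4}(\F_2)$ is empty, so good reduction at $2$ forces the right side to vanish at $q=2$. Indeed $\tau_{12}(2)=-24$ and $\tau_{16}(2)=216$, and $-216+264-48=0$.
\end{rem}

\begin{cor}\label{cor:nonconstant}
Every odd prime power $q$ has a power $Q$ for which $t_Q$ is not constant on $M_{0,4}(\F_Q)$.
\end{cor}

\begin{proof}
Otherwise, fix $\lambda_0\in M_{0,4}(\F_q)$. For every power $Q=q^n$, the right side of \eqref{eq:moment} then equals $(Q-2)t_Q(\lambda_0)$. By the trace formula, both sides are integer combinations of functions $n\mapsto z^n$ with $z\in\mathbf C^\times$. So we have an identity in the group ring $\Z[\mathbf C^\times]$. Apply the ring homomorphism $[z]\mapsto|z|^u$, where $q^u=2$. The product goes to zero. The right side of \eqref{eq:moment} goes to $-2\cdot2^{15/2}-22\cdot2^{11/2}-48\neq0$.
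\end{proof}

\subsection{Tensor constructions}
Virtual systems are stable under sums, products, Adams operations, and pullback along the forgetful maps $M_{0,n}\to M_{0,n'}$. They are also stable under direct image with compact support along these maps, including the case $M_{0,3}=\Spec\Z$. Indeed, $M_{0,n}\to M_{0,n-1}$ is the complement of disjoint sections in $\PP^1$. A lisse sheaf is tame along these sections, because their generic points have characteristic zero. Its direct images are therefore lisse \cite[XIII, 2.1.11]{SGA7}.

\begin{proof}[Proof of Theorem \ref{thm:applications}, assuming Theorem \ref{thm:trace}]
Apply Corollary \ref{cor:nonconstant} to $q^4$ in case (1), and to $p^{4r}$ in case (2). We get $Q=p^s\geq81$, with $Q\equiv1\pmod4$, such that $t_Q$ is not constant.

Let $\Omega=\PP^1(\F_Q)$, and let $\varphi$ be the permutation $x\mapsto x^p$ of $\Omega$. Let $M$ be the moduli space of smooth genus zero curves marked by $\Omega$. A point of $M(\F_Q)$ is a permutation $x$ of $\Omega$, taken up to left multiplication by $\mathrm{PGL}_2(\F_Q)$. For an ordered quadruple $A$ of distinct elements of $\Omega$, let $t_A(x)$ be the value of $t_Q$ at the cross ratio of $x(A)$.

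The permutations with $t_A(x)=t_A(\mathrm{id})$ for all $A$ form a group $G$. It contains $\mathrm{P\Gamma L}_2(\F_Q)$ and is not $4$-transitive. We use the classification of multiply transitive groups \cite{Cam}: a $3$-transitive group whose degree $n>24$ is not a power of $2$ either contains the alternating group or is isomorphic to a subgroup of $\mathrm{P\Gamma L}_2(\F_{n-1})$. It gives $G=\mathrm{P\Gamma L}_2(\F_Q)$. Now form
\[
\prod_A\ \prod_{v\neq t_A(\mathrm{id})}(t_A-v),
\]
where $v$ runs over the values of $t_Q$. This is the trace function over $\F_Q$ of a virtual system $\mathcal G$ on $M$. It equals a nonzero integer $N$ at the $s$ points $\varphi^i$, and it vanishes on the rest of $M(\F_Q)$.

For (1), let $\lambda\in M_{0,4}(\F_q)$. Push $\mathcal G$ forward along the map that remembers the markings $0,1,\lambda,\infty\in\Omega$, and apply the Adams operation of degree $[\F_Q:\F_q]$. The resulting trace function over $\F_q$ is a nonzero multiple of the indicator function of the Galois orbit of $\lambda$.

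For (2), let $\sigma$ be the automorphism $x\mapsto x\circ\varphi$ of $M$. Represent $\mathcal G_\ell$ by a $\Z/2$-graded lisse sheaf, and form the $\sigma$-equivariant graded sheaf $\mathcal N=\bigotimes_{i\in\Z/s}\sigma^{i*}\mathcal G_\ell$, using the Koszul sign rule. Then $H=H^\bullet_c(M_{\overline\Q},\mathcal N)$ is unramified outside $\ell$.

Let $u_j$ be the supertrace on $H$ of the Frobenius $F$ at $p$ composed with $\sigma^{-j}$. The trace formula writes $u_j$ as a sum over the points with $F(x)=\sigma^j(x)$. Each local term is a product of traces of $\mathcal G$, one for each cycle of $i\mapsto i+j$ on $\Z/s$. Hence $u_j\in\Z$. If $j$ is a unit there is one cycle, and the local term is the trace of $\mathcal G$ at $x\in M(\F_Q)$. Since $F(\varphi^i)=\varphi^{i+1}$ and $\sigma^j(\varphi^i)=\varphi^{i+j}$, we find that $u_1=sN$ and that $u_j=0$ for all other units $j$.

The supertraces of $F$ on the eigenspaces of $\sigma$ are the numbers $s^{-1}\sum_j\zeta^ju_j$, for $\zeta^s=1$. If $a\in(\Z/s)^\times=\Gal(\Q(\mu_s)/\Q)$ fixes all of them, then $u_a=u_1$, so $a=1$. These numbers therefore generate $\Q(\mu_s)$, which contains $\mu_r$. Consider the irreducible representations which have nonzero multiplicity in the class of some eigenspace. By the primitive element theorem, a suitable direct sum $\rho$ of them has a trace of the required kind.

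It remains to find $Y$. The calculation of the local terms applies at almost all primes. So by Chebotarev's theorem, the classes of the eigenspaces do not change if we represent $\mathcal F_\ell$ by the complex in Theorem \ref{thm:trace}. With that choice, the K\"unneth formula makes $H$ a summand of a sum of shifts of $H^\bullet_c(Y_{\overline\Q},\Ql)$. Here $Y$ is a disjoint union of fiber products over $M$ of pullbacks of $b$.
\end{proof}

\section{Genus one curves with four marked points}
We now turn to Theorems \ref{thm:main} and \ref{thm:trace}. We write $\one_Z$ for the constant sheaf $\Ql$ on $Z$, and $\Psi$ and $\Phi$ for the nearby and vanishing cycle complexes over a strictly henselian trait.

\subsection{The family}
Let $g=x(x-1)(x-\lambda)$ and $h=h_0+h_1x+h_2x^2$. Over the affine space $\A^5\times M_{0,4}$ with coordinates $h_0,h_1,h_2,c,d$, consider the curve
\begin{equation}\label{eq:family}
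y^2+h(x)\,y=g(x)\big(c(c+h_2)\,x+d\big)
\end{equation}
in the total space of $\mathcal O_{\PP^1}(2)$. It has marked points $y=0$ above $0,1,\lambda$, and $y/x^2=c$ above $\infty$.

Conversely, take any equation $y^2+hy=f$ with $\deg h\leq2$ and $\deg f\leq4$, and a point above each element of $Z=\{0,1,\lambda,\infty\}$. A unique substitution $y\mapsto y+u(x)$ with $\deg u\leq 2$ brings it to the form \eqref{eq:family}. In particular, the four marked points play symmetric roles.

Only the origin gives a nonreduced curve, since $u=0$ if the equation is $(y-u)^2=0$. Every other member is smooth, or integral with one node or one cusp, or a union of two rational curves meeting in two nodes or one tacnode.

Scaling $y$ gives an action of $\Gm$. The quotient of the complement of the origin is
\[
\pi\colon X=\PP(1,1,1,1,2)\times M_{0,4}\longrightarrow M_{0,4}.
\]
The action is free except over the vertex $o=[0:0:0:0:1]$, which corresponds to $E_\lambda$. A neighborhood of $o$ is the quotient by $\mu_2$ of the chart $\A^4=\{d=1\}$. A sheaf on this neighborhood is the $\pm1$-invariant part of the direct image of its pullback to the chart.

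Let $j\colon U\to X$ be the locus of smooth curves. Let $K\subset X$ be the closed locus of curves with a cusp or a tacnode. For even $k$, the $k$th symmetric power of the relative $H^1$ descends to a lisse sheaf $\V_k$ on $U[1/\ell]$. Let $C^1$, $C^2$ and $\Sigma$ be the quotients by $\Gm$ of the universal curve, of its fiber square, and of its scheme of singular points. We call the following complexes on $X[1/\ell]$ \emph{standard}:
\[
j_!\V_k\ \ (k\text{ even}),\qquad\one_K,\qquad\text{the direct images of }\one_{C^1},\ \one_{C^2}\text{ and }\one_\Sigma .
\]

\subsection{Local acyclicity}
Let $\mathfrak M$ be the stack of curves of the five types listed above, and let $\mathfrak M_n$ be the $n$th fiber power of its universal curve. The definitions of the standard complexes make sense on $\mathfrak M$, and hence on $\mathfrak M_n$.

If $C$ is a singular curve in $\mathfrak M$, then $H^1(C,T_C)=0$. Indeed $T_C=\mathcal Hom(\mathfrak j,\omega_C)$, where $\mathfrak j$ is the image of $\Omega_C$ in $\omega_C\cong\mathcal O_C$, and this proper ideal has no sections. So the first order deformations of $C$ are given by the Tjurina algebras of its singular points.

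\begin{lem}\label{lem:acyclic}
Let $C$ be a curve in $\mathfrak M$ with $n\geq0$ distinct singular points marked. Over any strictly henselian trait on which $\ell$ is invertible, the standard complexes on $\mathfrak M_n$ have no vanishing cycles at this point.
\end{lem}

\begin{proof}
Suppose that $C$ is at worst nodal. Then $\mathfrak M_n$ is smooth over $\Z$ near the point, and the singular curves form a relative normal crossings divisor. The cohomology sheaves of a standard complex are lisse on each stratum. They are tame, as the strata have generic characteristic zero. So the complex is locally acyclic \cite[XIII, 2.1.11]{SGA7}.

For the cusp and the tacnode we use the versal families
\[
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,\qquad y^2+(x^2+b_1x+b_2)y=b_2'x^2+b_3x+b_4 .
\]
If the singular point is marked, translate the marking to $(0,0)$, so that $a_6=0$, respectively $b_4=0$. In each case the base is an affine space on which $\Gm$ acts with positive weights, given by the subscripts. The standard complexes are equivariant, and they are constant along the zero section.

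Richarz \cite{Ric} proves that hyperbolic localization of $\Gm$-equivariant complexes commutes with nearby cycles. In the present case this says that $\Psi$ commutes with restriction to the zero section. Hence $\Phi$ vanishes at the origin.
\end{proof}

\begin{lem}\label{lem:versal}
Let $C$ be a singular member of \eqref{eq:family} over an algebraically closed field, not lying over the origin or the vertex $o$. Let $n$ be the number of its marked points which are singular. Then the map $\A^5\times M_{0,4}\to\mathfrak M_n\times M_{0,4}$ that remembers these $n$ points is smooth at $C$.
\end{lem}

\begin{proof}
Suppose first that $x\colon C\to\PP^1$ is \'etale at one of the marked points, say $p_4$. Take a deformation of $C$ and of its $n$ singular marked points over an Artin ring. The line bundle $x^*\mathcal O(1)$ and its sections lift, so the map $x$ lifts. The smooth marked points lift as well. A M\"obius transformation puts the images of $p_1,p_2,p_3$ in the prescribed positions. As $x$ is \'etale at $p_4$, we can choose its lift above the prescribed fourth point. This verifies the lifting criterion for smoothness.

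Suppose now that $2y+h$ vanishes at all four marked points. In characteristic other than $2$, the branch divisor is then $Z$, and $C$ is smooth. So the characteristic is $2$ and $h=0$. The curve is $y^2=g(x)(c^2x+d)$, which is cuspidal, and $c\neq0$ because we are not at $o$. By symmetry, we may assume that the cusp lies above a point $x_0\neq\infty$. The derivatives of \eqref{eq:family} with respect to $h_0,h_1,h_2,d$ are
\begin{equation}\label{eq:KS}
y,\qquad xy,\qquad x^2y+cxg,\qquad g .
\end{equation}
Put $u=x-x_0$. Choose $v=y+\alpha+\beta u$ so that the equation becomes $v^2=u^3\cdot(\text{unit})$.

If $g(x_0)\neq0$, then $n=0$. The Tjurina algebra is free over $R=k[u]/(u^2)$ with basis $1,y$. The first two elements of \eqref{eq:KS} span $Ry$. The last two span the quotient, because $c\neq0$ and $g$ is a unit in $R$.

If $g(x_0)=0$, then $n=1$ and $\alpha=0$. The chart $a_6=0$ of Lemma \ref{lem:acyclic} identifies the tangent space of $\mathfrak M_1$ with $(u,v)/(v^2,u^3,u^2v)$, which has basis $u,u^2,v,uv$. The elements \eqref{eq:KS} have the same span there as $y,uy,cug,g$. This is the whole space, since $g$ has a simple zero at $x_0$.
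\end{proof}

The vertex is a smooth curve in every characteristic other than $2$. Vanishing cycles commute with smooth pullback and finite direct image, so the two lemmas give the following.

\begin{prop}\label{prop:acyclic}
Let $S$ be a strictly henselian trait over $M_{0,4}[1/\ell]$, and let $A$ be a standard complex on $X_S$. If the residue characteristic is not $2$, then $\Phi(A)=0$. If it is $2$, then $\Phi(A)$ is supported at $o$. In particular, the sheaves $R^i\pi_*A$ are lisse on $M_{0,4}[1/2\ell]$.
\end{prop}

\subsection{Point counts}
\begin{lem}\label{lem:counts}
Let $\lambda\in M_{0,4}(\F_q)$, where $q$ may be even.
\begin{enumerate}
\item The numbers of $\F_q$-points on the fibers of $X$, $C^1$, $C^2$ and $\Sigma$ over $\lambda$ are given by polynomials in $q$ which depend neither on $\lambda$ nor on the characteristic.
\item The fiber of $K$ has $(q+1)^2+a_q(\lambda)^2$ points if $q$ is odd, and $(q+1)^2+q$ points if $q$ is even.
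\end{enumerate}
\end{lem}

\begin{proof}
(1) It suffices to count on the cones over $\A^5$, after fixing the $x$-coordinates of the extra points.

A first point $(x,y)$ with $x\notin Z$ determines $d$ and imposes no other condition. A point in the same fiber as an earlier or marked point $(x,y')$ is subject to $(y-y')(y+y'+h(x))=0$. The resulting count is the same in all characteristics, because the values of $h$ at up to three points are independent coordinates. The only other case is that of two points with distinct $x,x'\notin Z$. Eliminating $d$ leaves
\[
\frac{y\,(y+h(x))}{g(x)}-\frac{y'(y'+h(x'))}{g(x')}=(x-x')\,c\,(c+h_2).
\]
The six linear factors are independent, so this is the split quadric in $\A^6$.

For a singular point $(x,y)$ with $x\notin Z$, we have $h(x)=-2y$, and $d$ is determined. The remaining condition is
\begin{equation}\label{eq:sing}
y\,\Big(h'(x)+y\,\frac{g'(x)}{g(x)}\Big)=g(x)\,c\,(c+h_2),
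\end{equation}
the split quadric in the coordinates $y,h'(x),c,h_2$. If $x\in Z$, say $x\neq\infty$, the conditions are $y=h(x)=0$ and $d=-c(c+h_2)x$. They define a copy of $\A^3$.

(2) For odd $q$, complete the square. A point of $\A^5$ is then a quartic $f$ together with square roots of its values on $Z$. The quartics over $K$ are the multiples of $l^3l'$, with $l$ and $l'$ linear. Averaging over scalars, we find that the count is
\[
\sum_{I\subset Z,\ |I|\text{ even}}\Big(\sum_{[l]}\prod_{x\in I}\epsilon(l(x))\Big)^2=(q+1)^2+0+a_q(\lambda)^2 .
\]

For even $q$, a singular point fails to be a node exactly when $h'(x)=0$. So the points of $K$ correspond to the points of $\Sigma$ satisfying this condition. Over $x\in Z$ they form a line. Over $x\notin Z$, equation \eqref{eq:sing} becomes the plane conic $g'(x)y^2=g(x)^2c(c+h_2)$. It is smooth, except at the unique zero of $g'=x^2+\lambda$, where it is a pair of rational lines.
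\end{proof}

\section{Vanishing cycles in characteristic two}
In Sections \ref{sec:nine} and \ref{sec:cusp}, $S$ denotes the strict henselization of $M_{0,4}$ at the generic point of its fiber in characteristic $2$. It has generic point $\eta$, closed point $s$ and inertia group $I$. Whenever $S$ is involved, $\ell$ is odd.

\subsection{The dimension of the vanishing cycles}\label{sec:nine}
We use three facts about the perverse $t$-structure on schemes of finite type over $S$, the last two due to Gabber. The functor $\Psi$ is $t$-exact from the generic to the special fiber \cite[4.5]{Ill94}. The functor $\Phi[-1]$ is $t$-exact from the total space to the special fiber \cite[4.6]{Ill94}. Extension by zero along an affine open immersion is $t$-exact \cite[2.4]{Ill03}.

\begin{prop}\label{prop:nine}
The complex $\Phi(j_!\V_{10})$ is a vector space of dimension $9$, placed at $o$ in degree $4$.
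\end{prop}

\begin{proof}
On the chart $\A^4_S$, the locus $U$ is the complement of the discriminant hypersurface. So $j_!\V_{10}[5]$ is perverse there. It is then perverse near $o$ on $X_S$, being a summand of a finite direct image. Hence $\Phi(j_!\V_{10})[4]$ is perverse, and it is supported at $o$ by Proposition \ref{prop:acyclic}. It remains to compute its Euler characteristic.

For a complex $A$ on $X_S$, let $\delta(A)$ be the Euler characteristic of the stalk $\Phi(A)_o$. It is additive and depends only on $A$ near $o$. For a standard complex, and for $\one_X$, proper base change gives
\[
\delta(A)=e(X_{\bar\eta},A)-e(X_{s},A),
\]
where $e$ denotes the Euler characteristic. By Lemma \ref{lem:counts}, $\delta$ vanishes on $\one_X$ and on the direct images from $C^1$, $C^2$ and $\Sigma$, while $\delta(\one_K)=8-5=3$.

The curves near $o$ are integral. So there $\Sigma$ maps bijectively onto $D=X\setminus U$, and
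\[
\delta(\one_D)=\delta(j_!\V_0)=0 .
\]
Let $W$ be the sheaf on $X$ defined by the tensor square of the relative $H^1$. The K\"unneth formula gives $\delta(W)=0$. The first cohomology of a cuspidal cubic is zero, and over the nodal cubics it has rank one and trivial square. Hence near $o$
\[
[W]=[j_!\V_2]+\LL\,[j_!\V_0]+[\one_D]-[\one_K].
\]
It follows that $\delta(j_!\V_2)=3$.

The Euler characteristics of the $\V_k$ on a geometric fiber of $U$ are integer combinations of those of the fiber powers of the curve. They are thus independent of $\ell$, and we may take $\ell=3$. They then depend only on the Brauer characters of the reductions modulo $3$, as representations of $\mathrm{SL}_2(\F_3)$. The $3$-regular elements of this group are $\pm1$ and the elements of order $4$. On these, $\Sym^{10}$ has Brauer character $(11,-1)$ and $\Sym^2$ has $(3,-1)$. So $[\Sym^{10}]=3[\Sym^2]+2[\Sym^0]$, and
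\[
\delta(j_!\V_{10})=3\,\delta(j_!\V_2)+2\,\delta(j_!\V_0)=9.\qedhere
\]
\end{proof}

\subsection{The contribution of the cuspidal curves}\label{sec:cusp}
Consider the fiber of $X$ over $\Q(\lambda)$. Let $\mathcal P$ be the direct sum of those simple constituents of the perverse sheaf $j_!\V_{10}[4]$ whose support is not equal to $K$.

\begin{lem}\label{lem:constituents}
Over $\Q(\lambda)$, and for every $\ell$, we have $\IC_K=\one_K[2]$ and
\[
\big[j_!\V_{10}[4]\big]=[\mathcal P]+(1+S[12])\,[\IC_K].
\]
\end{lem}

\begin{proof}
Let $\Gamma$ be the smooth connected curve of linear forms $l$ with square roots $u_x$ of $l(x)$ for $x\in Z$, taken up to scaling. It is a $(\Z/2)^3$-cover of $\PP^1$. Send a pair of points of $\Gamma$ to the quartic $l^3l'$ with square roots $u_x^3u_x'$. This gives a finite bijective map $(\Gamma\times\Gamma)/(\Z/2)^3\to K$. So $K$ is an irreducible rational homology manifold, which is the first claim.

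By Lemma \ref{lem:versal}, the map to $\mathfrak M$ is smooth at the generic point of $K$. The cuspidal cubic has connected automorphism group. Hence the constituents with support $K$ add up to $M\otimes\IC_K$, for a representation $M$ of $\Gal(\overline\Q/\Q)$. We can compute $M$ at the origin of the plane of curves $y^2=x^3+a_4x+a_6$.

On this plane, $j_!\V_{10}[2]$ has two constituents besides $M$. One is $\IC(\V_{10})$. The other is $\one_D[1]$, where $D$ is the discriminant curve: the local monodromy invariants of $\V_{10}$ form the trivial sheaf of rank one, and $D$ is unibranch.

The punctured plane is a $\Gm$-torsor over $\Mb_{1,1}$. The intersection cohomology of $\Mb_{1,1}$ with coefficients in $\V_{10}$ is $S[12]$, in degree one \cite{Del69}. So the stalk of $\IC(\V_{10})$ at the origin is $S[12]$, in degree $-1$. As the stalk of $j_!\V_{10}$ is zero, we get $0=-S[12]-1+[M]$.
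\end{proof}

\begin{lem}\label{lem:legendre}
The representation $\Sym^2H^1(E_\lambda)$ of $I$ has no trivial constituent.
\end{lem}

\begin{proof}
Let $x$ be the abscissa of a point of order $3$, and put $w=(x^2+\lambda)/2$. The division equation $3x^4-4(1+\lambda)x^3+6\lambda x^2-\lambda^2=0$ can be rewritten as
\[
3w^2=\lambda^2+(1+\lambda)x^3 .
\]
So $x$ and $w$ are integral. In the residue field, $x^2=\lambda$ and $(w+\lambda)^2=(1+x)^2x^3$. The residue field therefore contains a fourth root of $\lambda$, and the division polynomial is irreducible over $\eta$.

Thus $I$ permutes the four subgroups of order $3$ transitively. Its image in $\mathrm{SL}_2(\F_3)$ then contains the quaternion group. Since the $j$-invariant is integral, the criterion of N\'eron--Ogg--Shafarevich \cite[IX]{SGA7} shows that $I$ acts on $H^1(E_\lambda)$ through a finite nonabelian subgroup of $\mathrm{SL}_2$. Such a subgroup has no invariants in the adjoint representation.
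\end{proof}

\begin{prop}\label{prop:unramified}
For every $\ell$, every $i$, and every summand $P$ of $\mathcal P$, the Galois representation $H^i(X_{\overline{\Q(\lambda)}},P)$ extends to a lisse sheaf on $M_{0,4}[1/\ell]$.
\end{prop}

\begin{proof}
By purity of the branch locus, it suffices to show that inertia acts trivially on $\Psi(P)$ at each codimension one point of $M_{0,4}[1/\ell]$. In residue characteristic other than $2$, this follows from Proposition \ref{prop:acyclic} and the exactness of $\Psi$. So we work over $S$.

For a perverse sheaf $A$ on $X_\eta$, let $R(A)$ be the quotient of $\Psi(A)$ by the largest subobject on which $I$ acts trivially. Given an exact sequence $0\to A'\to A\to A''\to0$, the map $R(A')\to R(A)$ is injective, and its cokernel surjects onto $R(A'')$. By Proposition \ref{prop:nine}, $R(j_!\V_{10}[4])$ is supported at $o$ and has dimension at most $9$. Since $S[12]$ is unramified at $2$, Lemma \ref{lem:constituents} shows that $R(\mathcal P)$ and $R(\IC_K)$ are supported at $o$, and that
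\[
\dim R(\mathcal P)+3\dim R(\IC_K)\leq9 .
\]

By Lemma \ref{lem:counts}(2) and Chebotarev's theorem, the cohomology of $K_{\bar\eta}$ has class
\[
(1+\LL)^2+\LL+[\Sym^2H^1(E_\lambda)].
\]
By Lemma \ref{lem:legendre}, its nontrivial $I$-constituents have total dimension at least $3$. This cohomology is that of $\Psi(\IC_K)$, where nontrivial constituents can only come from $R(\IC_K)$. So $\dim R(\IC_K)\geq3$, and therefore $R(\mathcal P)=0$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
Let $\mathcal F'_\ell$ be the alternating sum of the lisse sheaves which Proposition \ref{prop:unramified} attaches to $\mathcal P$. By Lemma \ref{lem:constituents},
\[
\mathcal F'_\ell=[R\pi_*j_!\V_{10}]-(1+S[12])\,[R\pi_*\one_K]
\]
at the generic point. By Proposition \ref{prop:acyclic}, the same holds on all of $M_{0,4}[1/2\ell]$. Completing the square as in Lemma \ref{lem:counts}, we see that for odd $q$ the trace at $\lambda\in M_{0,4}(\F_q)$ is
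\[
\sum_{I\subset Z,\ |I|\text{ even}}T(I)-(1+\tau_{12})\big((q+1)^2+a_q(\lambda)^2\big).
\]
By Proposition \ref{prop:moment}, this differs from $t_q(\lambda)$ by a fixed integer polynomial in $q$ and $\tau_{12}$. We obtain $\mathcal F$ by subtracting the same polynomial in $\LL$ and $S[12]$.

For the last assertion, $\V_{10}$ is a summand of a shift of the direct image of $\Ql$ from the tenth fiber power of the curve over $U$. Also, $\LL$ and $S[12]$ occur as summands in the cohomology of $\PP^1$ and of the coarse space of $\Mb_{1,11}$. Signs are accounted for by shifts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal P_m$ be the part of $\mathcal P$ of weight $m$. Let $\mathcal H^{m,i}_\ell$ be the lisse sheaf on $M_{0,4}[1/\ell]$ given by $H^i(X_{\overline{\Q(\lambda)}},\mathcal P_m)$. It is of geometric origin. It is pure of weight $m+i$, and hence geometrically semisimple \cite{Del80,BBD}.

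We first check compatibility. Gabber's theorem \cite{Fuj,Zhe} says that over a finite field, intermediate extension preserves compatibility of pure perverse sheaves. By induction on the support, the weight graded pieces of compatible perverse sheaves are then compatible. Given two primes $\ell$ and $\ell'$, apply this to $j_!\V_{10}[4]$ on the closed fibers over a small dense open subscheme of $M_{0,4}$, and remove the terms $\IC_K$ and $S[12]\otimes\IC_K$. We find that the $\mathcal P_m$ are compatible. So are their individual cohomology groups, as these have different weights. Thus each $\mathcal H^{m,i}$ is a compatible system with good reduction everywhere.

By Corollary \ref{cor:nonconstant}, one of these systems, say $\mathcal H$, has nontrivial geometric monodromy for some prime. To finish, we show that if the geometric monodromy group $G_\ell$ of $\mathcal H_\ell$ is finite for one $\ell$, then it is trivial for all $\ell$.

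Let $B$ be the cover of $M_{0,4}$, defined over a number field, which corresponds to $G_\ell$. Given $\ell'$, reduce $B$ modulo a large prime. On a dense open subset, the characteristic polynomial of Frobenius on $\mathcal H_{\ell'}$ depends only on the degree of the point. By Chebotarev's theorem and semisimplicity, $\mathcal H_{\ell'}$ is geometrically constant on this reduction. By tame specialization it is geometrically constant on $B$. So $G_{\ell'}$ is a quotient of $G_\ell$. By symmetry, all the $G_{\ell'}$ are the same finite quotient $G$ of the geometric fundamental group.

Now let $p$ be any prime, and choose $\ell\neq p$. The sheaf $\mathcal H_\ell$ is lisse on $M_{0,4}$ over $\Z_p$. By Abhyankar's lemma \cite[XIII, 5.5]{SGA1}, the local monodromies at $0$, $1$ and $\infty$ have order prime to $p$ in $G$. As $p$ is arbitrary, they are trivial. They generate $G$, so $G=1$.
\end{proof}

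\begin{thebibliography}{SGA7}

\bibitem[Abr]{Abr} V.~A. Abrashkin, \emph{Galois modules of group schemes of period $p$ over the ring of Witt vectors}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{51} (1987), 691--736.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[Bir]{Bir} B.~J. Birch, \emph{How the number of points of an elliptic curve over a fixed prime field varies}, J. London Math. Soc. \textbf{43} (1968), 57--60.

\bibitem[Cam]{Cam} P.~J. Cameron, \emph{Finite permutation groups and finite simple groups}, Bull. London Math. Soc. \textbf{13} (1981), 1--22.

\bibitem[CPT]{CPT} S.~Canning, D.~Petersen and O.~Ta\"ibi, \emph{The low degree cohomology of compactifications of $A_g$}, arXiv:2601.05888.

\bibitem[CL]{CL} G.~Chenevier and J.~Lannes, \emph{Automorphic forms and even unimodular lattices}, Springer, 2019.

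\bibitem[CT]{CT} G.~Chenevier and O.~Ta\"ibi, \emph{Discrete series multiplicities for classical groups over $\Z$ and level $1$ algebraic cusp forms}, Publ. Math. IH\'ES \textbf{131} (2020), 261--323.

\bibitem[Del69]{Del69} P.~Deligne, \emph{Formes modulaires et repr\'esentations $\ell$-adiques}, S\'eminaire Bourbaki, exp. 355 (1969).

\bibitem[Del80]{Del80} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[Fon]{Fon} J.-M. Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$}, Invent. Math. \textbf{81} (1985), 515--538.

\bibitem[Fuj]{Fuj} K.~Fujiwara, \emph{Independence of $\ell$ for intersection cohomology (after Gabber)}, Adv. Stud. Pure Math. \textbf{36} (2002), 145--151.

\bibitem[Iha]{Iha} Y.~Ihara, \emph{Horizontal divisors on arithmetic surfaces associated with Belyi uniformizations}, in: The Grothendieck theory of dessins d'enfants, London Math. Soc. Lecture Note Ser. \textbf{200} (1994).

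\bibitem[Ill81]{Ill81} L.~Illusie, \emph{Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e (d'apr\`es P.~Deligne)}, Ast\'erisque \textbf{82--83} (1981), 161--172.

\bibitem[Ill94]{Ill94} L.~Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque \textbf{223} (1994), 9--57.

\bibitem[Ill03]{Ill03} L.~Illusie, \emph{Perversit\'e et variation}, Manuscripta Math. \textbf{112} (2003), 271--295.

\bibitem[Kat]{Kat} N.~M. Katz, \emph{Rigid local systems}, Ann. of Math. Stud. \textbf{139}, Princeton University Press, 1996.

\bibitem[Lov]{Lov} L.~Lov\'asz, \emph{Operations with structures}, Acta Math. Acad. Sci. Hungar. \textbf{18} (1967), 321--328.

\bibitem[Ric]{Ric} T.~Richarz, \emph{Spaces with $\Gm$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. \textbf{28} (2019), 251--289.

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

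\bibitem[SGA7]{SGA7} A.~Grothendieck, P.~Deligne and N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique}, Lecture Notes in Math. \textbf{288} and \textbf{340}, Springer, 1972--1973.

\bibitem[SY]{SY} R.~Shimizu and N.~Yamaguchi, \emph{On branched coverings of the projective line over the integers}, arXiv:2608.15057.

\bibitem[Zhe]{Zhe} W.~Zheng, \emph{Th\'eor\`eme de Gabber d'ind\'ependance de $l$}, arXiv:1608.06191.

\end{thebibliography}

\end{document}
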